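\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Quasi-periodic Schr\"odinger operators that never become insulators, or do so many times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the dependence on the coupling $\lambda$ of one-frequency discrete Schr\"odinger operators with potential $\lambda v$. For every irrational frequency we give non-constant smooth, even Gevrey, functions $v$ for which absolutely continuous spectrum carries a fixed positive fraction of the states at every $\lambda$. Thus the Sorets--Spencer theorem fails for smooth potentials, which answers a question of S.~Klein. We also construct trigonometric polynomials for which the absolutely continuous spectrum disappears and then returns at any prescribed finite set of couplings.
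\end{abstract}

\section{Introduction}

Let $v$ be a real function on $\T=\R/\Z$, let $\omega$ be irrational, and let
\begin{equation}\label{H}
(H_{\lambda,\theta}u)_n=-u_{n+1}-u_{n-1}+\lambda v(\theta+n\omega)u_n,\qquad u\in\ell^2(\Z).
\end{equation}
Extending a bound of Herman \cite{He}, Sorets and Spencer \cite{SS} proved that if $v$ is analytic and non-constant, then for large $\lambda$ the Lyapunov exponent $L(E)$ (defined in Section~\ref{s:blocks}) is positive at all energies. In particular there is no absolutely continuous (a.c.) spectrum. For Diophantine frequencies, Klein \cite{K1,K2} obtained the same conclusion for Gevrey functions that are not flat at any point. He asked in \cite{K2} whether the exponent stays positive throughout the spectrum for very smooth potentials that have flat parts.

We show that the answer is no, and that such an operator need not become an insulator at any coupling. For analytic $v$ it must eventually become one. We show that it can first lose and regain its a.c.\ spectrum as often as we like, at couplings chosen in advance.

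Write $\Sigma$ for the spectrum of \eqref{H}, which does not depend on $\theta$, and $\mu_{\lambda,\theta}$ for the spectral measure of $\delta_0$. Anderson localization means pure point spectrum with exponentially decaying eigenfunctions.

\begin{thm}\label{t:smooth}
Let $\omega$ be irrational, and let $I$ be a closed arc such that $I$, $I+\omega$, $I+2\omega$ are pairwise disjoint. Let $\varphi\not\equiv0$ be a real $C^\infty$ function supported in the interior of $I$, and put
\begin{equation}\label{v}
v(\theta)=\varphi(\theta)-\varphi(\theta-2\omega).
\end{equation}
There is $c>0$ such that for every $\lambda\in\R$:
\begin{description}
\item[(a)] $0\in\Sigma$ and $L(0)=0$;
\item[(b)] $H_{\lambda,\theta}$ has non-empty a.c.\ spectrum for every $\theta$;
\item[(c)] $\int_\T\mu^{\rm ac}_{\lambda,\theta}(\R)\,d\theta\ge c$.
\end{description}
\end{thm}

The function $\varphi$ may be taken in any Gevrey class of order greater than one, or in any non-quasi-analytic Denjoy--Carleman class.

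\begin{thm}\label{t:analytic}
Let $\omega_0$ be irrational, let $0<\lambda_1<\dots<\lambda_N$, and let $\epsilon>0$. Put
\[
\Lambda=\{\lambda\ge\epsilon:\ |\lambda-\lambda_j|\ge\epsilon\text{ for all }j\}.
\]
There are a real trigonometric polynomial $v$, an open interval $J\ni0$ and $\delta>0$ with the following properties, where $\omega$ ranges over the irrationals with $|\omega-\omega_0|<\delta$.
\begin{description}
\item[(a)] If $\lambda\in\Lambda$, then $L(E)>1$ for all $E\in\R$, and $H_{\lambda,\theta}$ has no a.c.\ spectrum for any $\theta$.
\item[(b)] If $\lambda\in\Lambda$, then $H_{\lambda,\theta}$ has Anderson localization for a.e.\ $(\omega,\theta)$.
\item[(c)] If $|\lambda-\lambda_j|<\delta$ for some $j$, then $\Sigma\cap J\ne\emptyset$, and the spectrum of $H_{\lambda,\theta}$ in $J$ is purely a.c.\ for a.e.\ $\theta$.
\end{description}
These properties persist under small analytic perturbations of $v$.
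\end{thm}

Since the spectrum is a.c.\ at small coupling, taking $\epsilon$ small gives at least $2N+1$ passages between presence and absence of a.c.\ spectrum. In both theorems the a.c.\ spectrum that we find lies near $E=0$. We do not claim that the rest of the spectrum is a.c.

Outside the analytic class, large coupling has also been studied by Eliasson \cite{E} for transversal Gevrey potentials, by Wang and Zhang \cite{WZ} for $C^2$ potentials shaped like the cosine, and by Bjerkl\"ov \cite{Bj1}, who excludes some energies and frequencies. Jitomirskaya, Levi and Stoiber \cite{JLS} recently proved localization for monotone potentials with flat parts. In the other direction, large potentials with a vanishing exponent or with a.c.\ spectrum were constructed in \cite{Bj2,WY,BK}. There the shape of the potential, or the frequency, is adapted to its size, whereas in Theorem~\ref{t:smooth} both are fixed. The mosaic models of \cite{WXYZZ} do have a.c.\ spectrum at all couplings, but their potentials vanish on a periodic set of sites and are not of the form \eqref{H} with continuous $v$. The return of extended states, called reentrant localization, was observed numerically in dimerized chains \cite{RMTB}. Yildiz and Tanatar \cite{YT} have established one such return, in part of one band of a chain of weakly coupled dimers. We know of no earlier proof of even one return for \eqref{H}.

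Both proofs use finite blocks of potential values that have the same transfer matrix at $E=0$ as the zero potential. Such blocks are familiar from random dimer and polymer models \cite{DWP,JSS}. The point here is their dependence on $\lambda$. The block $(x,0,-x)$ has this property at every coupling, which is impossible for integrable bumps in the continuum \cite{KS}. An inverse eigenvalue problem gives blocks that have it at $\lambda_1,\dots,\lambda_N$. Most of the work goes into showing that, away from these couplings, the second kind of block leaves no energy with zero exponent.

\section{Transparent blocks}\label{s:blocks}

Put
\[
S(t)=\mat{t}{-1}{1}{0},\qquad R=S(0),\qquad U(t)=\mat1t01 .
\]
Then $S(t+s)=U(s)S(t)$ and $R^2=-\Id$. The cocycle of \eqref{H} is $A(\theta)=S(\lambda v(\theta)-E)$. For any cocycle we write
\[
A_n(\theta)=A(\theta+(n-1)\omega)\cdots A(\theta),\qquad
L_n=\frac1n\int_\T\log\|A_n(\theta)\|\,d\theta,\qquad L=\lim_n L_n=\inf_n L_n .
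\]
We refer to \cite{DF} for the standard theory.

For a word $b=(b_1,\dots,b_m)\in\C^m$ let $T(b)=S(b_m)\cdots S(b_1)$ and $b^*=(-b_m,\dots,-b_1)$. Call $b$ \emph{transparent} if $T(b)=R^m$. A concatenation of transparent words is transparent. Since $S(-t)RS(t)=U(-t)R^2U(t)R=-R$, induction on $m$ shows that
\begin{equation}\label{mirror}
(b,0,b^*)\ \text{ is transparent for every word }b.
\end{equation}

\begin{prop}\label{p:g}
Let $0<\lambda_1<\dots<\lambda_N$ and $m=2N+1$. There is $g\in(0,\infty)^m$ such that the positive zeros of $\lambda\mapsto T(\lambda g)_{11}$ are exactly $\lambda_1,\dots,\lambda_N$, and $T(t,\lambda_jg,-t)$ is independent of $t\in\C$ for each $j$.
\end{prop}

\begin{proof}
Any $m$ distinct real numbers are the eigenvalues of exactly one real symmetric tridiagonal matrix that has positive off-diagonal entries and is invariant under reversal of the indices \cite{Ha,dBG}. Let $\mathcal J$ be this matrix for the numbers $0,\pm\lambda_1,\dots,\pm\lambda_N$. Changing the sign of its diagonal gives a matrix conjugate to $-\mathcal J$. By uniqueness, the diagonal is therefore zero. The off-diagonal entries satisfy $a_k=a_{m-k}$.

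Define $g$ by $g_{N+1}=1$ and $g_kg_{k+1}=a_k^{-2}$, so that $g_k=g_{m+1-k}$. Let $\Gamma={\rm diag}(g)$, and let $\Delta$ be the adjacency matrix of the path on $m$ vertices. Then
\[
T(\lambda g)_{11}=\det(\lambda\Gamma-\Delta),\qquad \lambda\Gamma-\Delta=\Gamma^{1/2}(\lambda-\mathcal J)\Gamma^{1/2},
\]
which gives the first claim.

The kernel of $\lambda_j\Gamma-\Delta$ is spanned by one vector $\psi$ with $\psi_1=1$. By symmetry $\psi_m=\pm1$. Thus the first column of $T(\lambda_jg)$ is $(0,\pm1)$, that is, $T(\lambda_jg)=\pm RU(s)$ for some $s$. Finally, $S(-t)RU(s)S(t)=-U(s)R$.
\end{proof}

The potential of Theorem~\ref{t:analytic} will be built from the word
\begin{equation}\label{w}
w(x_1,x_2,\chi)=(x_1,\,0,\,-x_1,\ x_2,\ \chi g,\ -x_2,\ \chi g^*),\qquad x_1,x_2,\chi\in\C,
\end{equation}
of length $\ell=2m+5$. Its entries $w_0,\dots,w_{\ell-1}$ are linear forms in $(x_1,x_2,\chi)$. By \eqref{mirror} and Proposition~\ref{p:g},
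\begin{equation}\label{wt}
\lambda_jw(x_1,x_2,\chi)\ \text{ is transparent if $x_2=0$ or $\chi=1$.}
\end{equation}

\section{Absolutely continuous spectrum at every coupling}

In this section $v$ is given by \eqref{v}. Put $M=\lambda\varphi(\theta)$ and $F=S(-E)$. We first collect the effect of each block $(M,0,-M)$ at a single site.

\begin{prop}\label{p:conj}
Let $G(\theta)=F^{-2}S(-M-E)\,F\,S(M-E)$. There is a smooth map $B:\T\to SL(2,\R)$, homotopic to a constant, with $A(\theta)B(\theta)=B(\theta+\omega)G(\theta)$.
\end{prop}

\begin{proof}
For $\theta\in I$ set
\[
B(\theta+\omega)=A(\theta)G(\theta)^{-1},\qquad B(\theta+2\omega)=FB(\theta+\omega)F^{-1},
\]
and let $B=\Id$ outside $(I+\omega)\cup(I+2\omega)$. We have $G=F$ wherever $\varphi=0$. Hence $B$ is smooth, and letting $\lambda\to0$ deforms it to $\Id$. The required identity is immediate except on $I+2\omega$. For $\theta\in I$,
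\[
A(\theta+2\omega)B(\theta+2\omega)=S(-M-E)FS(M-E)G(\theta)^{-1}F^{-1}=F.
\]
This equals $B(\theta+3\omega)G(\theta+2\omega)$, because $B(\theta+3\omega)=\Id$.
\end{proof}

At $E=0$ we have $G=R$. All solutions are then bounded, which proves Theorem~\ref{t:smooth}(a).

\begin{rmk}
This argument applies to any diffeomorphism $\tau$ of a compact manifold in place of the rotation, with $v=\varphi-\varphi\circ\tau^{-2}$ and $I,\tau I,\tau^2I$ disjoint. Thus $L(0)=0$ at all couplings also occurs for Gevrey potentials over the multi-frequency shift and the skew-shift, the two models of \cite{K2}.
\end{rmk}

On the energy scale $(1+\lambda^2)^{-1}$, long products of $G$ are close to constant rotations, uniformly in $\lambda$. Note that $e^{aR}$ is the rotation by the angle $a$. Put
\[
a_\lambda=\frac{1+\lambda^2\int_\T\varphi^2}{2(1+\lambda^2)} .
\]
These numbers lie between two positive constants.

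\begin{prop}\label{p:av}
Fix an integer $r\ge0$ and $s_0>0$, and take $E=\dfrac{s}{n(1+\lambda^2)}$. As $n\to\infty$ through multiples of $4$,
\[
\sup_{\lambda\in\R,\ 0\le s\le s_0}\|G_n-e^{a_\lambda sR}\|_{C^r}\longrightarrow0 .
\]
\end{prop}

\begin{proof}
We use the submultiplicative norm $\sum_{i\le r}\|\partial^i\cdot\|_\infty/i!$, in which constant rotations have norm one. All error terms below are in this norm and are uniform in $\lambda$. Since $F^2=-(\Id+EF)$,
\[
G=(\Id+EF)^{-1}\big(\Id+E\,U(-M)FU(M)\big)F .
\]
The entries of $U(-M)FU(M)$ have degree at most two in $M$. With $t=s/n=(1+\lambda^2)E$ we therefore get
\[
G=\big(\Id+tY+O(t^2)\big)R,\qquad Y=\frac1{1+\lambda^2}\mat{-M}{-1-M^2}{0}{M}.
\]
Write $Y=\frac{1+M^2}{2(1+\lambda^2)}R+Y'$. The matrix $Y'$ is symmetric and traceless, so $R^{-1}Y'R=-Y'$. Moreover, $Y$ is a combination of $1,\varphi,\varphi^2$ with bounded matrix coefficients. Unique ergodicity of the rotation by $2\omega$, applied to these three functions and their derivatives, gives
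\[
\eta_k:=\sup_\lambda\Big\|\frac1k\sum_{j=0}^{k-1}R^{-j-1}Y(\cdot+j\omega)R^{j+1}-a_\lambda R\Big\|_{C^r}\longrightarrow0 .
\]
For a fixed multiple $k$ of $4$ it follows that
\[
\|G_k-e^{a_\lambda ktR}\|_{C^r}\le kt\eta_k+O_k(t^2).
\]
Split $G_n$ into $\lfloor n/k\rfloor$ such products and a remainder, which is $\Id+O_k(t)$. We obtain
\[
\|G_n-e^{a_\lambda sR}\|_{C^r}\le\exp\big(s_0\eta_k+O_k(1/n)\big)-1 .
\]
Let $n\to\infty$ and then $k\to\infty$.
\end{proof}

Let $\rho(\alpha,A)\in\T$ be the fibered rotation number of a cocycle homotopic to a constant over the rotation by $\alpha$. It is invariant under conjugacies homotopic to a constant, and $\rho(n\alpha,A_n)=n\rho(\alpha,A)$. It lies within $C\|A-e^{aR}\|_\infty$ of $a/2\pi$, with $C$ absolute. For \eqref{H} it equals $\mathcal N(E)/2$, where $\mathcal N$ is the continuous distribution function of the density of states $d\mathcal N=\int\mu_{\lambda,\theta}\,d\theta$.

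We use the following theorem of Argentieri and Fayad, which is the smooth version of a result of Avila, Fayad and Krikorian \cite{AFK}.

\begin{prop}[\cite{AF}]\label{p:AF}
There are an integer $r$ and $\epsilon_0>0$ such that for every irrational $\alpha$ there is a Borel set $\mathcal Q(\alpha)\subset\T$ of measure at least $1/2$ with the following property. If $A\in C^\infty(\T,SL(2,\R))$ is within $\epsilon_0$ of a constant rotation in $C^r$, and $\rho(\alpha,A)\in\mathcal Q(\alpha)$, then $(\alpha,A)$ is continuously conjugate to a cocycle of rotations.
\end{prop}

\begin{rmk}
For a.e.\ $\omega$, infinitely many of the numbers $4^k\omega$ satisfy one fixed Diophantine condition. For such $\omega$ the classical smooth KAM theorem can replace Proposition~\ref{p:AF} below.
\end{rmk}

\begin{proof}[Proof of Theorem~\ref{t:smooth}(b),(c)]
Choose $s_0$ with $a_\lambda s_0\ge4\pi$ for all $\lambda$. By Proposition~\ref{p:av} we can fix $n$, independent of $\lambda$, such that for $0\le s\le s_0$
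\[
\|G_n-e^{a_\lambda sR}\|_{C^r}<\epsilon_0,\qquad
{\rm dist}\Big(\frac n2\mathcal N(E)-\frac{a_\lambda s}{2\pi},\,\Z\Big)<\frac14 .
\]
By continuity the nearest integer does not depend on $s$. Hence $n\mathcal N(E)/2$ increases by more than $1$ as $s$ runs over $[0,s_0]$. The set
\[
\mathcal E=\Big\{0\le E\le\frac{s_0}{n(1+\lambda^2)}:\ \frac n2\mathcal N(E)\in\mathcal Q(n\omega)\ \ {\rm mod}\ 1\Big\}
\]
therefore has $d\mathcal N$-measure at least $1/n$.

For $E\in\mathcal E$, Proposition~\ref{p:AF} applies to $(n\omega,G_n)$. Together with Proposition~\ref{p:conj}, it shows that all solutions of $H_{\lambda,\theta}u=Eu$ are bounded, for every $\theta$. On a set of such energies the spectral measures are purely a.c., and if the set has positive Lebesgue measure then its spectral projection is non-zero \cite{GP,Si,DF}. The first fact gives
\[
\int_\T\mu^{\rm ac}_{\lambda,\theta}(\mathcal E)\,d\theta=d\mathcal N(\mathcal E)\ge\frac1n ,
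\]
which is (c). In particular $|\mathcal E|>0$, and the second fact gives (b).
\end{proof}

\section{Positive Lyapunov exponent away from the prescribed couplings}\label{s:pos}

We turn to Theorem~\ref{t:analytic}, and take $\omega=\omega_0$ unless stated otherwise. The potential will depend on a large parameter $K$. Constants may depend on $\omega_0$, $\epsilon$ and the $\lambda_j$, but not on $K,\lambda,E,\theta$.

Choose a closed arc $I$ such that the arcs $I+j\omega$, $0\le j<\ell$, are pairwise disjoint. Choose closed arcs $I_0\subset I_1\subset I$ of positive length, each in the interior of the next. Fix entire $1$-periodic functions $f_1,f_2,f_3$, real on $\R$, such that:
\begin{description}
\item[(i)] $f_1$ and $f_2$ are $<2$ on $\T$, $>1$ on $I_0$, and $<-20$ outside $I_1$;
\item[(ii)] $f_3>20$ on $I_1$ and $f_3<-20$ outside $I$;
\item[(iii)] the constant $1$ and the translates $f_i(\cdot+k\omega)$, $1\le i\le3$, $k\in\Z$, are linearly independent.
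\end{description}
To find them, take trigonometric polynomials satisfying (i) and (ii) with a margin. Add to the $i$-th a small non-zero multiple of $\sum e^{-p^2}\cos2\pi p\theta$, the sum being over $p>0$ with $p\equiv i$ mod $3$. Suppose that a finite sum $\sum c_{i,k}f_i(\cdot+k\omega)$ is constant. Its Fourier coefficients show that $\sum_kc_{i,k}z^k$ vanishes at $z=\exp(2\pi\sqrt{-1}\,p\omega)$ for all large $p\equiv i$. So all $c_{i,k}$ vanish.

Define
\begin{equation}\label{vK}
x_i=e^{Kf_i},\qquad\chi=\frac{x_3}{1+x_3},\qquad
v_K(\theta)=\sum_{j=0}^{\ell-1}w_j(x_1,x_2,\chi)(\theta-j\omega).
\end{equation}
Let $h=h_0/K$, where the constant $h_0>0$ is so small that $K|f_i(z)-f_i({\rm Re}\,z)|\le1$ for $|{\rm Im}\,z|\le2h$. In this strip ${\rm Re}\,x_3>0$. Hence $v_K$ is holomorphic there, and
\begin{equation}\label{chi}
|\chi|\le\min(1,|x_3|),\qquad|1-\chi|\le|x_3|^{-1}.
\end{equation}

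The next proposition says that a pair of opposite barriers which is not transparent can be tuned to expand any given vector, whatever matrix follows it.

\begin{prop}\label{p:bar}
Let $Q\in SL(2,\R)$ and $a,a'\in\R$, and put
\[
Z(s)=S(a'-s)\,Q\,S(a+s),\qquad p=Q_{11},\qquad p'=aQ_{11}+Q_{12}.
\]
Suppose that $0<\kappa\le1$, $s_0\ge4/\kappa$, $|p|\ge\kappa$ and $|p'|\le s_0p^2/\kappa$. Then for every $B\in SL(2,\R)$ and $\xi\in\R^2$ there is $s\in[0,s_0]$ with
\[
\|BZ(s)\xi\|\ge\frac{\kappa}{16}\sqrt{s_0}\,\|\xi\| .
\]
\end{prop}

\begin{proof}
The first coordinate of $QS(a+s)\xi$ is $u(s)=(p'+ps)\xi_1-p\xi_2$. Using $\det Q=\det B=1$, one computes
\begin{equation}\label{area}
\det\big(BZ(s)\xi,\ BZ(s')\xi\big)=(s'-s)\big(u(s)u(s')-\xi_1^2\big).
\end{equation}
Let $u_*=\max_{[0,s_0]}|u|$. Then $s_0|p\xi_1|\le2u_*$, and hence
\[
|\xi_1|\le\frac{u_*}2,\qquad|\xi_2|\le\frac{u_*+|p'\xi_1|}{|p|}\le\frac{3u_*}\kappa,\qquad\|\xi\|\le\frac{4u_*}\kappa .
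\]
Let $s$ be an endpoint with $|u(s)|=u_*$, and let $s'\in[0,s_0]$ be at distance $s_0/4$ from it. Then $|u(s')|\ge u_*/2$, so \eqref{area} has modulus at least $s_0u_*^2/16$. One of the two vectors in \eqref{area} therefore has norm at least $\sqrt{s_0}\,u_*/4$.
\end{proof}

The actual heights of the barriers are dictated by $\theta$. Condition (iii) nevertheless allows us to tune them, at any fixed scale $n$.

\begin{prop}\label{p:fin}
Let $v=v_K$ and $\sigma=K+\log\lambda$. For every $n\ge2\ell$,
\[
\liminf_{K\to\infty}\ \inf_{\lambda\in\Lambda,\,E\in\R}\ \frac{L_n(E)}{\sigma}\ \ge\ \frac{|I_0|}4 .
\]
\end{prop}

\begin{proof}
\emph{Step 1: freeing the heights.} Let $X$ be the vector with entries $X_{i,k}=x_i(\theta+k\omega)$, where $1\le i\le3$ and $-\ell<k<n$. Formula \eqref{vK} expresses $A_n(\theta)$ as a rational matrix function $\mathcal A(X)$. The product
\[
P(X)=\mathcal A(X)\prod_k(1+X_{3,k})^\ell=\sum_\alpha C_\alpha X^\alpha
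\]
is a polynomial. Its coefficients depend on $\lambda$ and $E$, while $\alpha$ runs over a fixed set of $q=q(n)$ multi-indices.

We have $X^\alpha=e^{K\gamma_\alpha(\theta)}$. By (iii), $\gamma_\alpha-\gamma_\beta$ is analytic and non-constant for $\alpha\ne\beta$, so its distribution has no atoms. Suppose that the norms of two non-zero terms of $P$ are within a factor $2q$ of each other. Then $\gamma_\alpha-\gamma_\beta$ lies in an interval of length $2K^{-1}\log2q$ that does not depend on $\theta$. Thus this happens only on a set of $\theta$ whose measure tends to $0$ as $K\to\infty$, uniformly in $\lambda$ and $E$.

Outside this exceptional set, $\|P(X)\|\ge\frac12\max_\alpha\|C_\alpha\|X^\alpha$. Consequently
\begin{equation}\label{free}
\|A_n(\theta)\|\ge\frac1{2q}\|\mathcal A(X')\|\quad\text{whenever }0\le X'_{i,k}\le X_{i,k}\text{ and }X'_{3,k}=X_{3,k}\text{ for all }i,k.
\end{equation}

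\emph{Step 2: choosing the barriers.} Call $k\in[0,n-\ell]$ a visit if $\theta+k\omega\in I_0$, and let $\nu(\theta)$ be the number of visits. The blocks $[k,k+\ell)$ of different visits are disjoint.

First set all $X'_{1,k}$ and $X'_{2,k}$ to zero. By (ii), the potential on each of these blocks is then $w(0,0,1)+O(e^{-20K})$. By (i), at each visit we may raise $X'_{1,k}$ or $X'_{2,k}$ to any value in $[0,e^K]$. This adds $s$ and $-s$ to two values of $\lambda v$ in that block, where $0\le s\le s_0:=\lambda e^K=e^\sigma$. So we get a factor $Z(s)$ as in Proposition~\ref{p:bar}. We check its hypotheses in two cases.

By Proposition~\ref{p:g}, $\det(\Gamma-t\Delta)\ne0$ for $t$ in the compact set $\{0\}\cup\{1/\lambda:\lambda\in\Lambda\}$. Hence there is $\eta>0$ such that
\[
|\det(\Gamma+\Gamma'-\lambda^{-1}\Delta)|\ge\eta
\]
for all $\lambda\in\Lambda$ and all diagonal $\Gamma'$ with $\|\Gamma'\|\le2\eta$. Let $K$ be large.
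\begin{itemize}
\item If $|E|\le\eta\lambda$, we raise $X'_{2,k}$. The matrix $Q$ comes from the $m$ sites that carry $g$, and $p=\lambda^m\det(\Gamma+\Gamma'-\lambda^{-1}\Delta)$ with $\Gamma'$ as above. Thus $|p|\ge\eta\lambda^m$ and $|p'|\le C\lambda^{m+1}$.
\item If $|E|>\eta\lambda$, we raise $X'_{1,k}$. The matrix $Q$ comes from a single site, and both $p$ and $a$ equal $-E+O(\lambda e^{-20K})$. Thus $|p|\ge|E|/2\ge\eta\epsilon/2$ and $|p'|\le4p^2+1$.
\end{itemize}
Since $\lambda\ge\epsilon$, in both cases the hypotheses hold with a constant $\kappa>0$.

\emph{Step 3: tuning.} We now have
\[
\mathcal A(X')=B_\nu Z_\nu(s_\nu)\cdots B_1Z_1(s_1)B_0,
\]
where the $B_i\in SL(2,\R)$ do not depend on $s_1,\dots,s_\nu$. Start from a unit vector $\xi$ with $\|B_0\xi\|\ge1$, and choose $s_1,\dots,s_\nu$ successively by Proposition~\ref{p:bar}. By \eqref{free},
\[
\log\|A_n(\theta)\|\ge\nu(\theta)\Big(\frac\sigma2-C\Big)-\log2q
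\]
outside the exceptional set. On that set we use $\log\|A_n\|\ge0$ and $\nu\le n$. Since $\int\nu\ge n|I_0|/2$ and $\sigma\ge K+\log\epsilon\to\infty$, integration gives the result.
\end{proof}

It remains to pass from fixed scales to the limit. As in \cite{SS}, we move to a complex line on which the cocycle is hyperbolic. The idea of locating such a line from finite-scale information appears in \cite{AJS}, and Step 2 below is a form of the avalanche principle of \cite{GS}.

\begin{prop}\label{p:lim}
Let $\omega_k\to\omega_0\notin\mathbb Q$ and $\sigma_k\to\infty$. On a fixed strip $|{\rm Im}\,z|<h_1$, let $A^{(k)}$ be $1$-periodic meromorphic $SL(2,\C)$-valued functions, regarded as cocycles over $\omega_k$. Suppose that there are $1$-periodic holomorphic functions $D^{(k)}$ such that $D^{(k)}A^{(k)}$ is holomorphic and
\[
|D^{(k)}|\ge1\ \text{on }\R,\qquad|D^{(k)}|,\ \|D^{(k)}A^{(k)}\|\le e^{C\sigma_k}\ \text{in the strip}.
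\]
If $\liminf_kL_n(A^{(k)})/\sigma_k\ge c>0$ for every large $n$, then $\liminf_kL(A^{(k)})/\sigma_k\ge c$.
\end{prop}

\begin{proof}
We drop the superscript $k$. It suffices to prove the bound along a subsequence of any given subsequence. So assume that $L_n/\sigma_k\to l_n$ for every $n$. By subadditivity, $l_n\to\gamma\ge c$. Choose $n=n_k\to\infty$ so slowly that $L_n/\sigma_k$ and $L_{2n}/\sigma_k$ both tend to $\gamma$.

\emph{Step 1: a good line.} Let $\mathcal S$ be the family of periodic subharmonic functions on the strip that are $\le C$ everywhere and $\ge0$ on $\R$. Every sequence in $\mathcal S$ has a subsequence that converges in $L^1_{\rm loc}$, together with its first derivatives, to a subharmonic function \cite[Theorems 3.2.12, 3.2.13]{Ho}. The means of these functions over horizontal lines are convex in $y={\rm Im}\,z$, at most $C$, and non-negative at $y=0$. They are therefore uniformly Lipschitz for $|y|\le h_1/2$.

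Put
\[
u_k(z)=\frac{\log\|A_n(z)\|}{n\sigma_k},\qquad d_k(z)=\frac1{n\sigma_k}\sum_{j=0}^{n-1}\log|D(z+j\omega_k)| .
\]
Both $d_k$ and $u_k+d_k$ belong to $\mathcal S$, so we may assume that they converge in $W^{1,1}_{\rm loc}$. The functions $\sigma_k^{-1}\log|D|$ and $\sigma_k^{-1}\log\|DA\|$ also belong to $\mathcal S$, so they and their difference are bounded in $L^1_{\rm loc}$. Since $\|A^{-1}\|=\|A\|$,
\[
|u_k(z+\omega_k)-u_k(z)|\le\frac{\log\|A(z)\|+\log\|A(z+n\omega_k)\|}{n\sigma_k}\longrightarrow0\quad\text{in }L^1_{\rm loc}.
\]
Similarly $d_k(\cdot+\omega_k)-d_k\to0$. The two subharmonic limits are thus invariant under translation by $\omega_0$, and hence are convex functions of $y$ alone.

It follows that $u_k\to W(y)$ in $W^{1,1}_{\rm loc}$ with $W$ continuous. The Lipschitz bound on the means gives $W(0)=\gamma$. By Fubini's theorem, along a subsequence the convergence holds in $W^{1,1}(\T)$ on almost every horizontal line, and so it is uniform on such a line. The same argument applies with $2n$ in place of $n$.

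Fix $0<\beta<1/10$ and put $\mu=e^{\gamma n\sigma_k}$. We conclude that there are arbitrarily small $y$ such that, for all large $k$, the function $D$ has no zeros on the line ${\rm Im}\,z=y$, and on that line
\begin{equation}\label{AP}
\mu^{1-\beta}\le\|A_n\|\le\mu^{1+\beta},\qquad\|A_{2n}\|\ge\mu^{2-2\beta}.
\end{equation}

\emph{Step 2: growth on the line.} For $z$ on this line let $B_j=A_n(z+jn\omega_k)$. Choose unit vectors with $B_je_j=\|B_j\|e_j'$. Then $B_j$ differs from the rank one map $\xi\mapsto\|B_j\|\langle\xi,e_j\rangle e_j'$ by a matrix of norm $\|B_j\|^{-1}$. By \eqref{AP},
\[
\mu^{2-2\beta}\le\|B_{j+1}B_j\|\le\mu^{2+2\beta}|\langle e_j',e_{j+1}\rangle|+3\mu^{2\beta}.
\]
For large $k$ this gives $|\langle e_j',e_{j+1}\rangle|\ge2\alpha$, where $\alpha=\mu^{-4\beta}/4$.

Let $\xi$ be a unit vector with $|\langle\xi,e_j\rangle|\ge\alpha$. Then $\|B_j\xi\|\ge\alpha\|B_j\|$. The component of $\xi'=B_j\xi/\|B_j\xi\|$ orthogonal to $e_j'$ has norm at most $\alpha^{-1}\|B_j\|^{-2}\le\alpha/2$. Hence $|\langle\xi',e_{j+1}\rangle|\ge\alpha$. By induction,
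\[
\|B_{j-1}\cdots B_0\|\ge(\mu^{1-5\beta}/4)^j\qquad(j\ge1).
\]
The Lyapunov exponent on the line is thus at least $(1-5\beta)\gamma\sigma_k-\log4$.

The Lipschitz bound of Step 1 holds at every scale. So this exponent differs from $L$ by at most $C'|y|\sigma_k$, with $C'$ depending only on $C$ and $h_1$. Let $k\to\infty$, and then $y,\beta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:analytic}(a),(b)]
We claim that for $v=v_K$ with $K$ large,
\begin{equation}\label{pos}
L(E)\ge\frac{|I_0|}8(K+\log\lambda)\ge2\qquad\text{for all }\lambda\in\Lambda,\ E\in\R.
\end{equation}
For $|E|>\lambda e^{3K}$ this is clear, since $|v_K|\le Ce^{2K}$ and $L\ge\log(\min|\lambda v_K-E|-1)$. For $|E|\le\lambda e^{3K}$, the bounds required in Proposition~\ref{p:lim} hold with
\[
h_1=1,\qquad\sigma=K+\log\lambda,\qquad D(z)=\prod_{j=0}^{\ell-1}\big(1+x_3(z-j\omega)\big).
\]
A sequence of counterexamples to \eqref{pos} with $K\to\infty$ would therefore contradict Propositions~\ref{p:fin} and~\ref{p:lim}.

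Fix such a $K$. We show that $L>1$ on $\Lambda\times\R$ whenever $\omega$ is an irrational close to $\omega_0$ and $v$ is real analytic and uniformly close to $v_K$ on $|{\rm Im}\,z|\le h$. Otherwise there are $\omega_k\to\omega_0$, $v^{(k)}\to v_K$, $\lambda^{(k)}\in\Lambda$ and $E_k$ with $L\le1$. Necessarily $E_k=O(\lambda^{(k)})$.

If $\lambda^{(k)}$ has a bounded subsequence, this contradicts \eqref{pos}. Indeed, the exponent of an analytic cocycle is jointly continuous in the cocycle and the frequency at irrational frequencies \cite{BJ,AJS}.

Suppose instead that $\lambda^{(k)}\to\infty$. By \eqref{pos}, $v_K$ is not constant. So the set where $|\lambda^{(k)}v^{(k)}-E_k|\le(\lambda^{(k)})^{1/2}$ has measure tending to zero, and $L_n\ge(\frac12-o(1))\log\lambda^{(k)}$ for every $n$. Proposition~\ref{p:lim}, with $D=1$ and $\sigma_k=\log\lambda^{(k)}$, gives $L\to\infty$. This is again a contradiction.

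For all such $\omega$ and $v$, positivity of $L$ excludes a.c.\ spectrum for every $\theta$ \cite{LS}. This is (a). Bourgain and Goldstein proved that, for an analytic potential, positivity of $L$ at all energies for a set of frequencies implies Anderson localization for each phase and almost every frequency in that set; see \cite{BG} and \cite[Chapter~10]{Bo}. With Fubini's theorem this gives (b).
\end{proof}

\section{Absolutely continuous spectrum near the prescribed couplings}

Let $L(E,y)$ be the Lyapunov exponent of $A(\cdot+iy)$. An energy $E\in\Sigma$ is \emph{subcritical} if $L(E,y)=0$ for all small $|y|$. We need the following results of Avila.

\begin{prop}[\cite{A3,A1,A2}]\label{p:avila}
Let $v$ be real analytic and $\omega$ irrational. The function $y\mapsto L(E,y)$ is even, convex and piecewise affine, with slopes in $2\pi\Z$. If $E\in\Sigma$ and the right slope at $y=0$ is zero, then $E$ is subcritical. If all spectral energies in an open interval are subcritical, then for a.e.\ $\theta$ the spectrum in that interval is purely a.c.
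\end{prop}

The last statement combines the almost reducibility theorem with \cite[Corollary~1.6]{A1}. We apply it after controlling the cocycle at $E=0$ and treating $E$ as a perturbation. Zhang \cite{Z} obtained an interval of a.c.\ spectrum for the potentials of \cite{Bj2} from a single energy in a similar way.

\begin{prop}\label{p:up}
Let $v=v_K$, $\omega=\omega_0$ and $\lambda\in\{\lambda_1,\dots,\lambda_N\}$. For $|E|\le1$ and $|y|\le h$,
\[
L(E,y)\le Ce^{8K}\big(e^{-20K}+|E|\big).
\]
\end{prop}

\begin{proof}
Put $\eta=e^{-20K}+|E|$ and $z=\theta+iy$. If $\theta\notin I$, then $x_1(z)$, $x_2(z)$ and $\chi(z)$ are $O(e^{-20K})$, by (i), (ii) and \eqref{chi}. So if $\theta$ lies in none of the arcs $I+j\omega$, $0\le j<\ell$, then $A(z)=R+O(\eta)$.

Now let $\theta\in I$. For the same reason,
\[
v_K(z+j\omega)=w_j(x_1,x_2,\chi)(z)+O(e^{-20K}),\qquad0\le j<\ell .
\]
If $\theta\in I_1$, then $\chi(z)=1+O(e^{-20K})$. Otherwise $x_2(z)=O(e^{-20K})$. In either case, \eqref{wt} shows that the word $(\lambda v_K(z+j\omega)-E)_{0\le j<\ell}$ is within $O(\eta)$ of a transparent word. Four of its entries are $O(e^{2K})$ and the others are $O(1)$. Hence
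\[
A_\ell(z)=R^\ell+O(e^{8K}\eta).
\]
Apart from fewer than $\ell$ factors at each end, every $A_n(z)$ is a product of at most $n$ matrices of these two kinds. Each of them has norm at most $1+Ce^{8K}\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:analytic}(c)]
Let $J=(-e^{-9K},e^{-9K})$, and recall that $h=h_0/K$. For large $K$ and each $\lambda=\lambda_j$, Proposition~\ref{p:up} gives
\begin{equation}\label{open}
2\sinh L(0)<e^{-9K},\qquad L(E,h)<2\pi h\quad\text{for all }E\in\overline J .
\end{equation}
Fix $K$ so large that both \eqref{pos} and \eqref{open} hold. The exponent is upper semicontinuous and $\overline J$ is compact. So \eqref{open} remains true for $\omega$ near $\omega_0$, $\lambda$ near $\lambda_j$, and $v$ uniformly near $v_K$ on $|{\rm Im}\,z|\le h$.

Conjugating $H_{\lambda,\theta}$ by the weight $e^{\pm tn}$ changes it by an operator of norm at most $2\sinh t$. If $2\sinh t<{\rm dist}(E,\Sigma)$, the Green's function therefore decays at rate $t$, and $L(E)\ge t$. This is the Combes--Thomas bound
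\[
{\rm dist}(E,\Sigma)\le2\sinh L(E).
\]
The first inequality in \eqref{open} now gives $\Sigma\cap J\ne\emptyset$.

Let $E\in J$. By the second inequality, convexity and $L(E,0)\ge0$, the right slope of $L(E,\cdot)$ at $0$ lies in $[0,2\pi)$. By Proposition~\ref{p:avila} it is zero, all energies of $\Sigma\cap J$ are subcritical, and the spectrum in $J$ is purely a.c.\ for a.e.\ $\theta$.

Thus (a), (b) and (c) hold, with some $\delta>0$, for all real analytic $v$ close enough to $v_K$ on $|{\rm Im}\,z|\le h$. Since $v_K$ is holomorphic on a wider strip, we may take for $v$ a sufficiently long partial sum of its Fourier series.
\end{proof}

\end{document}
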